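# The Hölder equivalence problem for the Heisenberg groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an α-Hölder homeomorphism from ℝ^{2n+1} onto the Heisenberg group ℍⁿ, with its Carnot–Carathéodory distance, if and only if α < (n+1)/(n+2). The same condition is necessary and sufficient for an α-Hölder embedding of ℝ^k, for n+1 ≤ k ≤ 2n+1. This solves Gromov's Hölder equivalence problem for all Heisenberg groups, including the critical exponent. For ℍ¹ the threshold is 2/3, not the conjectured 1/2.

## 1. Introduction

Let d_c be the Carnot–Carathéodory distance on ℍ = ℍⁿ, and put

$$\alpha_n=\frac{n+1}{n+2}.$$

The identity ℝ^{2n+1} → (ℍ,d_c) is locally ½-Hölder. Gromov [G, 0.5.C–D] asked which Hölder exponents are possible for homeomorphisms and embeddings. The best previous results are the following.

* Gromov [G] proved that an α-Hölder embedding of an open subset of ℝ^k, k ≥ n+1, has α ≤ α_n. Other proofs and refinements are in [Z, BKP, HS, HMS]. The conjecture attributed to him is that α ≤ ½; see [LZ, HS].
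* Wenger and Young [WY] constructed proper degree-one maps ℝ³ → ℍ¹ with exponents arbitrarily close to 2/3. They also showed that α-Hölder maps into ℍ¹ are dense among continuous maps for α < 2/3. Their maps are far from injective.
* Schikorra [Sc] used convex integration to construct, for n ≥ 3, embeddings of the (n+1)-ball in ℍⁿ with some exponent α > ½. This disproved the embedding form of the conjecture in those dimensions. His appendix discusses an approach to discs in ℍ¹, described there as unverified.

To my knowledge, no homeomorphism with exponent above ½ was known for any n, and the case α = α_n was open.

Let d_R be a left-invariant Riemannian distance on ℍ, and let Γ be the integer lattice.

**Theorem A.** *Let n ≥ 1 and 0 < α < α_n. There are a Γ-equivariant homeomorphism f: ℍ → ℍ and constants C, β such that*

$$C^{-1}d_R(p,q)^{\beta}\le d_c(f(p),f(q))\le C\,d_R(p,q)^{\alpha}\qquad\text{whenever }d_R(p,q)\le1 .$$

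*The map f can be taken uniformly as close to the identity as desired. There is also a globally α-Hölder homeomorphism from Euclidean ℝ^{2n+1} onto (ℍ,d_c) with locally Hölder inverse.*

**Theorem B.** *An α_n-Hölder map from the closed ball in ℝ^{n+1} to (ℍⁿ,d_c) is never injective on the boundary sphere.*

**Corollary C.** *Let n+1 ≤ k ≤ 2n+1 and 0 < α ≤ 1. The following are equivalent.*

1. *α < α_n.*
2. *There is an α-Hölder homeomorphism ℝ^{2n+1} → ℍⁿ.*
3. *Some nonempty open subset of ℝ^k has a locally α-Hölder embedding in ℍⁿ.*
4. *Every continuous map from a compact metric space to ℍⁿ is a uniform limit of α-Hölder maps.*

By Darboux's theorem, the local Hölder equivalence problem has the same answer on every sub-Riemannian contact manifold. Theorem B also shows that an embedded Legendrian sphere bounds no α_n-Hölder ball. In particular, the 2/3-Hölder fundamental group of ℍ¹ is nontrivial, a case left open in [HMS].

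**Method.** We obtain f by Shub's argument [Sh], as a conjugacy between a dilation δ_ν and a piecewise linear (PL) expanding map of Γ∖ℍ. The dilation has Riemannian Lipschitz constant ν². The task is to find an expanding map in its homotopy class with Lipschitz constant about ν^{1/α_n}.

We take two ideas from [WY]. One can pack N^k cells of size about 1/N into a k-cell, and an orbit can drop to a lower skeleton only boundedly many times. We replace their collapsing maps by homeomorphisms fitted to a handle decomposition, in the sense of Smale and Shub–Sullivan [SS].

The main new point is a bound in the opposite direction. If boundedly many sheets pass through each handle, the rate of contraction can be bounded independently of the dilation factor. A comparatively small extra dilation then makes the map expanding, and expansion makes the conjugacy injective.

Theorem B is proved in Section 6 by an independent blow-up argument.

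## 2. Preliminaries

### The group

Put m = 2n+1. Write ℍ = ℝⁿ×ℝⁿ×ℝ with

$$(x,y,z)(x',y',z')=\bigl(x+x',\,y+y',\,z+z'+\tfrac12(y\cdot x'-x\cdot y')\bigr).$$

The words *affine* and *PL* refer to these coordinates. Left translations, right translations and the dilations δ_λ(x,y,z) = (λx,λy,λ²z) are affine.

We also use the coordinate w = z + ½x·y. The w-coordinate of the product above is w+w′+y·x′. The left-invariant contact form is θ = dw − y·dx. A PL map is *horizontal* if it pulls θ back to zero on each simplex. We have d_c(0,(x,y,z)) ≍ |x|+|y|+|z|^{1/2}.

Normalize d_R so that the coordinate vectors are orthonormal at 0. Then d_R ≤ d_c ≤ Cd_R + C. The symbol Lip always refers to d_R. For λ ≥ 1,

$$\operatorname{Lip}(\delta_\lambda)\le\lambda^2,\qquad \operatorname{Lip}(\delta_\lambda^{-1})\le\lambda^{-1}.\tag{1}$$

Let Γ be the lattice where x, y, w are integral, and let M = Γ∖ℍ. For an integer λ ≥ 1, a map Ψ is *λ-equivariant* if Ψ(γp) = δ_λ(γ)Ψ(p) for all γ ∈ Γ. *Equivariant* means 1-equivariant. Since M is compact, a λ-equivariant PL homeomorphism of ℍ is bi-Lipschitz for d_R.

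### Facts from PL topology

The disc theorem [RS, Chapters 3–4] says that two orientation-preserving PL embeddings of a cube in the interior of a connected oriented PL manifold of the same dimension differ by a compactly supported PL ambient isotopy. The same holds for embeddings of a standard cube pair in a locally flat pair of connected oriented manifolds, if both orientations are preserved. The isotopy then preserves the submanifold. We use two consequences.

**(D1)** Let χ, χ′ be PL charts centred at p, each taking a set P locally onto the same coordinate subspace. There is a PL homeomorphism U, supported arbitrarily near p, fixing p and preserving P, with χ′U = Rχ near p. Here R is a diagonal matrix with entries ±1.

**(D2)** Take two equally long lists of disjoint closed coordinate cubes in the interior of a cube in ℝ^k. If k = 1, assume they are in the same order. There is a PL isotopy of the large cube, fixed on its boundary, that starts at the identity and ends by taking each cube of the first list onto its partner by a translation and a positive scaling.

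For k ≥ 2, (D2) follows by moving one cube at a time in the connected complement of those already placed. For k = 1 it is clear.

Only when n ≥ 2 do we also need the theorem on close embeddings [E]; see also [DV, Chapter 5].

**(U)** Let K be a compact subpolyhedron of codimension at least 3 in a closed PL manifold. For each ε > 0, every PL embedding of K sufficiently close to the inclusion is obtained from the inclusion by a PL ambient ε-isotopy.

### Skeleta and dual skeleta

An *invariant triangulation* T is a triangulation of ℍ by affine simplices that is the lift of a triangulation of M. Such triangulations exist because M has an affine atlas. Let T′ be the barycentric subdivision of T.

Each point p is a convex combination Σ t_i b_{σ_i} of the barycentres of a flag σ_0 ⊂ … ⊂ σ_m, where dim σ_i = i. The functions

$$u_j=t_j+\dots+t_m,\qquad 1=u_0\ge u_1\ge\dots\ge u_m\ge u_{m+1}=0,$$

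are well defined, PL and Γ-invariant. The k-skeleton of T and the dual (m−k)-skeleton are

$$K_k=\{u_{k+1}=0\},\qquad L_k=\{u_k=1\}.$$

The set {u_k > u_{k+1}} is the disjoint union of the open stars O_σ in T′ of the barycentres of the k-simplices σ.

The link of b_σ is the join of ∂σ and the boundary of the dual cell of σ. These are PL spheres. Identify them by PL homeomorphisms with ∂[−1,1]^k and ∂[−1,1]^{m−k}, and extend over the join with b_σ ↦ 0. This gives a PL chart

$$(X,Y):O_\sigma\to\{(X,Y)\in\mathbb R^k\times\mathbb R^{m-k}:|X|+|Y|<1\},$$

$$|X|=1-u_k,\qquad |Y|=u_{k+1}.$$

In these charts |·| is the sup norm. We choose the charts equivariantly. The functions u_j with j ≤ k depend only on X, and those with j > k depend only on Y. The open simplex σ is {Y=0}, and its open dual cell is {X=0}.

Call a PL homeomorphism Ψ of ℍ *transverse* if, for every k:

* Ψ(K_{k−1}) ∩ L_k = ∅;
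* each point of Ψ(K_k) ∩ L_k is the centre of a PL chart taking these two sets locally to ℝ^k×0 and 0×ℝ^{m−k}.

A *crossing of index k* is a point p ∈ K_k with Ψ(p) ∈ L_k. If Ψ is transverse, then p = (a,0) in some O_σ and Ψ(p) = (0,b) in some O_τ, with dim σ = dim τ = k. The crossings form a closed discrete set.

## 3. From crossing numbers to Lipschitz bounds

**Proposition 1.** *Let Ψ be a transverse λ-equivariant PL homeomorphism, and let N, μ ≥ 1. Suppose that, for every k:*

* *each k-simplex contains at most N^k crossings of index k;*
* *each dual (m−k)-cell contains the images of at most μ crossings of index k.*

*Then there are a λ-equivariant PL homeomorphism Q of ℍ and a constant C_Q such that*

$$\operatorname{Lip}(Q^j)\le C_Q(8N)^j,\qquad \operatorname{Lip}(Q^{-j})\le C_Q(8\mu)^j\qquad(j\ge1).$$

*Proof.* **Step 1: a normal form at crossings.** We first arrange that near each crossing

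$$\Psi(X,Y)=\bigl(R(X-a),\;b+R'Y\bigr),\tag{2}$$

where R and R′ are diagonal with entries ±1.

Let p be a crossing of index k, and let χ be a transversality chart at Ψ(p). Put χ_1 = (X−a,Y) near p and χ_2 = (X,Y−b) near Ψ(p). By (D1), there is U, supported near p and preserving K_k, with χΨU = R_1χ_1 near p. Likewise there is V, supported near Ψ(p) and preserving L_k, with χ_2V = R_2χ near Ψ(p). Then χ_2VΨU = R_2R_1χ_1, which is (2).

Take the supports in W and Ψ(W), where W is a small neighbourhood of p that misses K_{k−1} and Ψ^{-1}(L_{k+1}). Choose these neighbourhoods disjoint for different crossings. Transversality, the crossings and their images are then unchanged. Make the choices for one crossing in each Γ-orbit, and extend U by Γ and V by δ_λΓ. We rename VΨU as Ψ.

**Step 2: handles.** Fix ϑ ∈ (½,1) with |a|,|b| < ϑ for all crossings. Let 0 < η < (1−ϑ)/2, and define two level functions

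$$\ell(p)=\max\{k:u_k(p)>\eta\},\qquad \ell^*(p)=\max\{k:u_k(p)>1-\eta\}.$$

The sets {ℓ=k} and {ℓ*=k} are the disjoint unions, over k-simplices σ, of

$$H_\sigma=\{|X|<1-\eta,\ |Y|\le\eta\}\quad\text{and}\quad H^*_\sigma=\{|X|<\eta,\ |Y|\le1-\eta\},$$

respectively.

Let g be the increasing homeomorphism of [0,1] that sends 1−η to η and is affine on either side of 1−η. Each top-dimensional simplex of T′ has affine coordinates 1 ≥ u_1 ≥ … ≥ u_m ≥ 0. Applying g to every coordinate preserves the simplex and all its faces. This defines an equivariant PL homeomorphism φ of ℍ with ℓ∘φ = ℓ*. It maps H\*_σ onto H_σ by

$$\varphi(X,Y)=\Bigl(\frac{1-\eta}{\eta}X,\ \frac{\eta}{1-\eta}Y\Bigr).\tag{3}$$

For all sufficiently small η, we claim:

(i) ℓ*(Ψp) ≤ ℓ(p) for every p.

(ii) If ℓ*(Ψp) = ℓ(p) = k, then p lies in the box {|X−a| < η, |Y| ≤ η} of a crossing of index k. Formula (2) holds on all these boxes.

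Indeed, the functions u_j and u_j∘Ψ descend to the compact manifold M. By transversality, no point has u_j(p) = 0 and u_j(Ψp) = 1. So for small η, no point has u_j(p) ≤ η and u_j(Ψp) > 1−η. This is (i).

In (ii) we have u_{k+1}(p) ≤ η and u_k(Ψp) > 1−η. By compactness, p is so near a crossing of index k that (2) applies. The two inequalities then read |Y| ≤ η and |X−a| < η.

Fix such an η. Take it so small that the cubes a+[−η,η]^k belonging to any one simplex are disjoint and lie in (−ϑ,ϑ)^k. Require the same of the cubes b+[−η,η]^{m−k} belonging to any one dual cell.

**Step 3: repacking.** Put ρ = 1/(8N) and ρ′ = 1/(8μ).

Let σ be a k-simplex with k ≥ 1. A grid with ⌈N⌉ cells on each side gives disjoint cubes a′+[−ρ,ρ]^k in (−½,½)^k, one for each crossing (a,0) in σ. If k = 1, keep their order. By (D2), there is a PL isotopy A_s, supported in [−ϑ,ϑ]^k, with A_0 the identity and

$$A_1(a'+\rho\xi)=a+\eta\xi\qquad(|\xi|\le1).$$

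Let s(t) be the PL function equal to 1 for t ≤ η, equal to 0 for t ≥ 2η, and affine in between. Define

$$\mathcal A(X,Y)=(A_{s(|Y|)}X,\;Y)\quad\text{on }\{|X|\le\vartheta,\ |Y|\le2\eta\}\subset O_\sigma .$$

On this set u_k > 2η ≥ u_{k+1}, so these sets are disjoint as σ ranges over all simplices. Make the choices equivariantly and extend by the identity. The result is an equivariant PL homeomorphism 𝒜. It preserves ℓ: on the displayed set it fixes u_j for j > k, while u_j > η for j ≤ k.

Similarly, for a k-simplex τ with k < m, choose disjoint cubes b′+[−ρ′,ρ′]^{m−k} in (−½,½)^{m−k}, one for each crossing image (0,b) in its dual cell. Keep their order if m−k = 1. Choose a PL isotopy B_s from the identity, supported in [−ϑ,ϑ]^{m−k}, with

$$B_1(b+\eta\xi)=b'+\rho'\xi\qquad(|\xi|\le1).$$

Define

$$\mathcal B(X,Y)=(X,\;B_{s(|X|)}Y)\quad\text{on }\{|X|\le2\eta,\ |Y|\le\vartheta\}\subset O_\tau .$$

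Here u_k > ϑ ≥ u_{k+1}, so these sets are disjoint as well. The set of crossing images is δ_λΓ-invariant. We therefore obtain a PL homeomorphism ℬ that commutes with δ_λΓ. It preserves ℓ*: on the displayed set it fixes u_j for j ≤ k, while u_j < 1−η for j > k.

**Step 4: the iterates.** Put

$$Q=\varphi\circ\mathcal B\circ\Psi\circ\mathcal A .$$

This is a λ-equivariant PL homeomorphism. By (i),

$$\ell(Qp)=\ell^*(\Psi\mathcal Ap)\le\ell(\mathcal Ap)=\ell(p).$$

If equality holds, (ii) shows that p = (a′+ρξ,Y) with |ξ| < 1 and |Y| ≤ η. On this box, (2) and (3) give

$$Q(a'+\rho\xi,\,Y)=\Bigl((1-\eta)R\xi,\ \frac{\eta b'+\rho'R'Y}{1-\eta}\Bigr).$$

So in the charts,

$$DQ=\operatorname{diag}\Bigl(\frac{1-\eta}{\rho}R,\ \frac{\rho'}{1-\eta}R'\Bigr).$$

Measure tangent vectors on each H_σ by the sup norm of its chart. This norm is defined almost everywhere and is uniformly comparable to the Riemannian norm. At almost every p with ℓ(Qp) = ℓ(p), we have

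$$\|DQ\|\le8N,\qquad\|(DQ)^{-1}\|\le8\mu .$$

At almost every other point, both norms are at most some C_1 ≥ 1, because Q is bi-Lipschitz.

The level drops at most m times along any orbit. The chain rule therefore gives, almost everywhere,

$$\|DQ^j\|\le C_1^m(8N)^j,\qquad\|(DQ^j)^{-1}\|\le C_1^m(8\mu)^j.$$

Returning to the Riemannian norm costs a factor independent of j. Since Q^{±j} are PL, these derivative bounds give the Lipschitz bounds. ∎

## 4. Maps with few crossings

The horizontal approximation below follows ideas of Gromov [G, §§3.4–3.5] and Young [Y]. We need in addition that it is induced, up to a small error, by ambient homeomorphisms of bounded complexity.

**Proposition 2.** *There are an invariant triangulation T and a constant C with the following property. For each integer λ ≥ 1 there is an equivariant PL homeomorphism h of ℍ such that:*

(a) *d_c(h(p),p) ≤ C for all p;*

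(b) *for each k-simplex σ, the set h(σ) is a union of at most C affine k-simplices;*

(c) *if k ≤ n, then h(σ) is covered by at most Cλ^k balls of d_c-radius 1/λ.*

A horizontal affine map of a k-simplex is Lipschitz for d_c, since it takes segments to horizontal segments. Its image is therefore covered by O(λ^k) balls of radius 1/λ.

### Proof for n = 1

It suffices to find one equivariant PL homeomorphism that makes every edge a horizontal polygonal arc. Perturb the vertices of T equivariantly so that no edge is vertical, and edges with a common vertex have nonparallel projections to the (x,y)-plane.

We use the triangle moves of knot theory. Suppose a triangle meets a polygonal graph exactly in one side, and that side has no branch point in its interior. Then a PL homeomorphism supported near the triangle replaces that side by the other two and fixes the rest of the graph. Our triangles are small, so all moves can be made equivariantly.

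Cut each nonhorizontal edge into short segments [p,q]. Let c be the midpoint of such a segment. Choose p′, q′ on the vertical line through c so that [p,p′] and [q′,q] are horizontal. These two points lie on opposite sides of c. Moves across pp′c and cq′q replace [p,q] by the path p, p′, q′, q.

These triangles lie in the vertical plane of the edge. If the segments are short, triangles from different edges meet only at common vertices of T, by the condition on projections. So the moves are allowed.

The remaining nonhorizontal segments are vertical and pairwise disjoint. Near each one, the graph lies in a vertical plane P. Cut the segment into pieces of small equal height t.

Write points as (v,z) with v ∈ ℝ², and left-translate a piece to the segment from (0,0) to (0,t). Choose v, v′ of length O(√t), strictly on the same side of P, spanning a triangle of area t. With the appropriate orientation, the path

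$$(0,0),\quad(v,0),\quad(v',t),\quad(0,t)$$

is horizontal. Two triangle moves in the tetrahedron with these vertices replace the piece by this path.

Use the same v, v′ for all pieces of a segment. Each tetrahedron meets P only in its own piece, and consecutive tetrahedra meet only in one vertex. For small t they miss the rest of the graph and the tetrahedra of other segments. These moves make the whole graph horizontal. ∎

### Proof for n ≥ 2

Perturb T so that the projection x: ℍ → ℝⁿ is injective on each simplex of K := K_n.

**Step 1: an equivariant horizontal PL map g_0: K → ℍ.** For a C¹ function u on ℝⁿ, let ju(x) be the point with coordinates x, y = ∇u(x), w = u(x). If u is quadratic, the coordinate z = u − ½x·∇u is affine. So if u is C¹ and piecewise quadratic on polyhedra, then ju is PL. It is horizontal because θ = dw − y·dx.

An element γ ∈ Γ with (x,y,w)-coordinates (a,b,e) acts on functions by

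$$(\gamma u)(x+a)=u(x)+b\cdot x+e.\tag{4}$$

Then γ·ju(x) = j(γu)(x+a).

Let B be the centred box spline with the n+2 directions e_1,…,e_n, (1,…,1) and (1,2,…,n). It is the density of Σ t_i v_i, where the v_i are these directions and the t_i are independent and uniform on [−½,½]. Any n of the directions are linearly independent. Hence B is compactly supported, C¹ and piecewise quadratic on polyhedra [BHR, Chapter I].

The Fourier transform of B is the product of the factors sin(v_i·ξ/2)/(v_i·ξ/2). At least three factors vanish at each nonzero ξ ∈ 2πℤⁿ. By Poisson summation, Σ_{i∈ℤⁿ} A(i)B(x−i) = A(x) for every affine function A.

For an integer N and a function c: N^{-1}ℤⁿ → ℝ, put

$$u_c(x)=\sum_\xi c(\xi)\,B(N(x-\xi)).$$

Since affine functions are reproduced, the map c ↦ u_c commutes with the action (4).

By compactness, choose radii 1 = r_0 ≥ r_1 ≥ … ≥ r_n > 0 with the following property. If τ, τ′ are faces of one simplex of K, any point within r_k of both x(τ) and x(τ′) is within r_{k−1} of x(τ∩τ′). In particular, no such point exists if the faces are disjoint. Take N so large that B(N·) is supported in the ball of radius r_n/2.

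By induction on k, choose functions c_σ for the k-simplices σ of K such that c_σ = c_τ on the r_k-neighbourhood of x(τ), for every proper face τ. These prescriptions are consistent: where those of τ and τ′ overlap, both equal c_{τ∩τ′}. Extend them arbitrarily for one simplex in each orbit, and use (4) for the others.

Now u_{c_σ} = u_{c_τ} near x(τ) whenever τ ⊂ σ. So the formula g_0(p) = ju_{c_σ}(x(p)), for p ∈ σ, defines the required map.

**Step 2: making it close to the inclusion.** For a large integer j, the triangulation δ_j^{-1}T is invariant and has mesh O(1/j). Let s: K → δ_j^{-1}K be an equivariant simplicial approximation of the inclusion, defined on a subdivision of K. Then

$$g=\delta_j^{-1}\circ g_0\circ\delta_j\circ s$$

is equivariant, PL and horizontal, and d_c(g(p),p) = O(1/j). Fix j large. Fix also a fine invariant subdivision S of K on whose simplices g is affine.

Since 2n < m, equivariant general position of the vertices gives maps g_1, g_2, … converging uniformly to g, affine on the simplices of S, that induce embeddings Γ∖K → M. We may assume all of them are as close to the inclusion as (U) requires. The codimension is n+1 ≥ 3. Applying (U) and lifting the small isotopy, we see that each g_i extends to an equivariant PL homeomorphism of ℍ.

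**Step 3: bounding the complexity.** Realize Γ∖T as a finite simplicial complex in a Euclidean space. Consider the polytopes g_i(τ) ∩ σ, for τ ∈ S and σ ∈ T. Modulo Γ there are boundedly many nonempty ones, uniformly in i. Each is cut out of σ by boundedly many affine equations and inequalities.

Extend these affine functions to the Euclidean space, cut all simplices along their zero sets, and subdivide barycentrically. This gives invariant subdivisions T_i of T, with boundedly many orbits of simplices, in which g_i(σ) is a subcomplex for every simplex σ of T in K.

Label the subcomplexes of Γ∖T_i that are the images of the simplices of T and of the sets g_i(σ). There are only finitely many isomorphism types of such labelled complexes. Pass to a subsequence of a single type and renumber it.

We obtain simplicial isomorphisms Γ∖T_1 → Γ∖T_i that preserve every simplex of Γ∖T. They lift to equivariant homeomorphisms s_i that preserve every simplex of T and carry g_1(σ) onto a Γ-translate of g_i(σ).

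Let h_1 be an equivariant PL homeomorphism extending g_1, and put h_i = s_i h_1. Property (a) holds uniformly in i. Each h_1(σ) is a finite union of affine simplices, each contained in a simplex of T_1. The map s_i is affine on these, so (b) holds uniformly too.

Finally, given λ, choose i with d_c(g_i,g) ≤ 1/(2λ) everywhere. Since g is one fixed horizontal PL map, h = h_i satisfies (c) with a constant independent of λ. ∎

### Counting crossings

**Proposition 3.** *For the triangulation of Proposition 2 there is a constant C with the following property. For every integer λ ≥ 1, some Ψ satisfies the hypotheses of Proposition 1 with*

$$N=C\lambda^{1/\alpha_n},\qquad\mu=C.$$

*Proof.* All constants here are independent of λ. Take h from Proposition 2 and put

$$\Psi(p)=\delta_\lambda(h(p))\cdot v,\qquad d_c(0,v)\le1.$$

This is a λ-equivariant PL homeomorphism.

Subdivide T so that h is affine on each simplex. Let Δ be the image under δ_λh of an open simplex of this subdivision, and let Δ′ be an open simplex of T′. Apply Sard's theorem to the map (p,q) ↦ p^{-1}q on Δ×Δ′. For almost every v, every Δv is transverse to every Δ′. Fix such a v.

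Simplices whose dimensions sum to less than m are then disjoint. So Ψ(K_k) and L_k meet only at interior points of complementary affine simplices, and Ψ is transverse. In particular, each affine piece of Ψ(σ) from (b) meets each simplex of L_k at most once, where k = dim σ. Indeed, the intersection is both convex and discrete.

An affine k-simplex in a fixed compact set is covered by Cλ^k Euclidean balls of radius 1/λ. Each of these is covered by Cλ balls of d_c-radius 1/λ. By (a), (b) and equivariance, h(σ) is covered by Cλ^{k+1} balls of d_c-radius 1/λ.

For k ≥ n+1 we have k+1 ≤ k/α_n. For k ≤ n we use (c) instead. In all cases, Ψ(σ) is covered by Cλ^{k/α_n} balls of d_c-radius 2. Each such ball meets boundedly many simplices of T′. Hence σ contains at most Cλ^{k/α_n} crossings of index k. This gives the value of N; the case k = 0 is trivial.

The preimage under Ψ of a dual cell has bounded diameter, by (a). It therefore meets boundedly many simplices σ. Each contributes boundedly many crossings to that cell, by (b). This gives μ. ∎

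## 5. Proof of Theorem A

**An expanding map.** By Propositions 1 and 3, there is an integer C_0, *independent of λ*, such that for each λ some λ-equivariant PL homeomorphism Q satisfies

$$\operatorname{Lip}(Q^j)\le C_Q(C_0\lambda^{1/\alpha_n})^j,\qquad \operatorname{Lip}(Q^{-j})\le C_Q\,C_0^{\,j}.$$

Put κ = 2C_0. Since α < α_n, we can fix λ so large that

$$\kappa^2C_0\lambda^{1/\alpha_n}<(\kappa\lambda)^{1/\alpha}.$$

Set E = δ_{κ^j}∘Q^j and ν = (κλ)^j. Then E is ν-equivariant. By (1),

$$\operatorname{Lip}(E)\le C_Q(\kappa^2C_0\lambda^{1/\alpha_n})^j,\qquad\operatorname{Lip}(E^{-1})\le C_Q2^{-j}.$$

For j large enough, we therefore have, for all p and q,

$$2\,d_R(p,q)\le d_R(Ep,Eq)\le\nu^{1/\alpha}d_R(p,q).\tag{5}$$

**The conjugacy.** The function d_c(Ep,δ_νp) is continuous and Γ-invariant, so it is at most some constant Δ. The equivariant maps f_i = δ_ν^{-i}E^i satisfy

$$d_c(f_{i+1}(p),f_i(p))\le\Delta\nu^{-i-1}.$$

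They converge uniformly to a continuous equivariant map f with d_c(f(p),p) ≤ Δ and fE = δ_νf. Consequently,

$$\bigl|\nu^id_c(f(p),f(q))-d_c(E^ip,E^iq)\bigr|\le2\Delta\qquad(i\ge0).\tag{6}$$

Let t = d_R(p,q) ∈ (0,1]. Choose the largest i with ν^{i/α}t ≤ 1. By (5), d_R(E^ip,E^iq) ≤ 1. Then (6) gives

$$d_c(f(p),f(q))\le C\nu^{-i}\le C\nu\,t^\alpha .$$

Now let t = d_R(p,q) > 0 be arbitrary. Choose the least i ≥ 0 with 2^it ≥ 2Δ+1. Since d_c ≥ d_R, (5) and (6) give

$$d_c(f(p),f(q))\ge\nu^{-i}.$$

So f is injective. For t ≤ 1, the right side is at least C^{-1}t^β with β = log₂ν.

The map f is proper because it has bounded displacement. It is open by invariance of domain. Hence it is a homeomorphism onto ℍ.

For a large integer r, the map δ_r^{-1}fδ_r has the same properties with other constants, and it moves points by at most Δ/r.

**A Euclidean domain.** Let ψ: ℝ^m → ℍ be the radial homeomorphism ψ(p) = log(1+|p|)·p/|p|. Its inverse is locally Lipschitz.

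At a point q ∈ ℍ, the Riemannian norm is at most C(1+|q|) times the Euclidean norm. So, as a map into (ℍ,d_R), ψ satisfies ‖Dψ(p)‖ ≤ C(1+|p|)^{α−1}. Integration along segments gives

$$d_R(\psi p,\psi q)\le C\min\{|p-q|,\,|p-q|^\alpha\}.$$

At all scales, d_c(f(p),f(q)) ≤ C max{d_R(p,q)^α, d_R(p,q)}. Thus f∘ψ is globally α-Hölder, and its inverse is locally Hölder. ∎

## 6. The critical exponent

In this section k = n+1 and α = α_n = k/(k+1). For a set A ⊂ ℝ^k, the symbol |A| denotes its Lebesgue measure.

We use mollification as in [HS, HMS]. Above the critical exponent, the relevant Jacobians tend to zero. At the critical exponent they are only bounded, and we must show that their weak limit vanishes.

### The Jacobian of the front

Let f: ℝ^k → (ℍ,d_c) be α-Hölder, with components x, y, w. Then

$$\begin{aligned}|x(q)-x(p)|+|y(q)-y(p)|&\le C|q-p|^\alpha,\\ |w(q)-w(p)-y(p)\cdot(x(q)-x(p))|&\le C|q-p|^{2\alpha}.\end{aligned}\tag{7}$$

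Let π = (x,w): ℍ → ℝ^k be the front projection, and put F = π∘f. Let f_ε be the mollification of f in the coordinates (x,y,z) by a radial kernel, and put F_ε = π∘f_ε. We have

$$|f_\varepsilon^*dx_i|+|f_\varepsilon^*dy_i|\le C\varepsilon^{\alpha-1},\qquad|f_\varepsilon^*\theta|\le C\varepsilon^{2\alpha-1}.\tag{8}$$

To check this at a point p, note that left translations are affine and so commute with mollification. We may thus assume f(p) = 0. On B(p,ε) we then have x, y = O(ε^α) and z = O(ε^{2α}), which gives (8).

The function det DF_ε is the coefficient of f_ε\*(dx_1∧…∧dx_n∧θ). It is uniformly bounded by (8), because

$$n(\alpha-1)+2\alpha-1=0.$$

**Lemma 4.** *As ε → 0, det DF_ε converges weak-\* in L^∞ to a function J_f with the following properties.*

(a) *For every bounded open V and every φ ∈ C_c(ℝ^k∖F(∂V)),*

$$\int_V\varphi(F)\,J_f=\int\varphi(\xi)\deg(F,V,\xi)\,d\xi .$$

(b) *For every ball B, the push-forward under F of the measure J_f dp on B is absolutely continuous.*

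(c) *If f_i → f locally uniformly with a common α-Hölder constant, then J_{f_i} → J_f weak-\*.*

*Proof.* Fix a ball B and put D_ε = deg(F_ε,B,·). On the closure of B, for t ≤ 1, we have |DF_t| + |∂_tF_t| ≤ Ct^{α−1}.

For ε′ < ε ≤ 1 and almost every ξ, the difference |D_ε(ξ) − D_{ε′}(ξ)| is at most the number of solutions (p,t) ∈ ∂B×[ε′,ε] of F_t(p) = ξ. The area formula gives

$$\|D_\varepsilon-D_{\varepsilon'}\|_{L^1}\le C\int_{\varepsilon'}^{\varepsilon}t^{k(\alpha-1)}\,dt\le C\varepsilon^{1/(k+1)}.\tag{9}$$

So ∫_B det DF_ε = ∫D_ε converges. Indicators of balls span a dense subspace of L¹, so the weak-\* limit exists.

Part (a) is the limit of the smooth degree formula. Part (b) follows from the identity ∫_B φ(F_ε) det DF_ε = ∫φD_ε for all φ ∈ C_c(ℝ^k), since D_ε converges in L¹.

For (c), the rate in (9) is uniform in i. For fixed ε, the mollified Jacobians converge locally uniformly as i → ∞. Hence ∫_B J_{f_i} → ∫_B J_f for every ball B, and the J_{f_i} are uniformly bounded. ∎

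**Proposition 5.** *For every α-Hölder map f: ℝ^k → (ℍ,d_c), we have J_f = 0 almost everywhere.*

*Proof.* **Step 1: reduction to a constant Jacobian.** Suppose that p_0 is a Lebesgue point of J_f with value c ≠ 0. The maps

$$p\mapsto\delta_{r^{-\alpha}}\bigl(f(p_0)^{-1}f(p_0+rp)\bigr)$$

send 0 to 0 and have the same Hölder constant as f. Their Jacobians are J_f(p_0+rp), because α(n+2) = k.

By Arzelà–Ascoli and Lemma 4(c), a subsequential limit as r → 0 has constant Jacobian c. Replace f by this limit. After reflecting the domain if necessary, we have J_f ≡ c > 0.

**Step 2: a volume inequality.** Let B be the open unit ball. The compact set F(∂B) has Hausdorff dimension at most n/α < k, so it is null. By Lemma 4(b), some point of B has its image outside F(∂B).

Choose an open ball W around this image that misses F(∂B). Let N be the value of deg(F,B,·) on W, and put Ω = B ∩ F^{-1}(W). Lemma 4(a) gives

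$$c\,|\Omega\cap F^{-1}(A)|=N|A|\quad\text{for Borel }A\subset W.\tag{10}$$

In particular,

$$|S|\le C|F(S)|\quad\text{for compact }S\subset\Omega.\tag{11}$$

**Step 3: F is a homeomorphism on some open set.** Suppose a fibre of F in Ω contained a continuum with more than one point. For small r, its closed r-neighbourhood would have measure at least C^{-1}r^{k−1}. The image of that neighbourhood would have measure at most Cr^{kα}. Since kα > k−1, this contradicts (11). So the fibres of F in Ω, which are compact, are totally disconnected.

We now argue as in [TY]. Each p ∈ Ω has arbitrarily small open neighbourhoods V with F(p) ∉ F(∂V). Lemma 4(a) and c > 0 give deg(F,V,F(p)) ≥ 1. Hence F is open on Ω. Applying this to disjoint neighbourhoods and comparing with (10) shows that each fibre has at most N points.

Take a fibre of maximal cardinality, and disjoint open neighbourhoods V_i ⊂ Ω of its points. Each point of the open set W′ = ⋂F(V_i) has exactly one preimage in each V_i. So F has a continuous inverse G: W′ → V_1 ∩ F^{-1}(W′).

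**Step 4: a contradiction.** Fix (x⁰,w⁰) ∈ W′. By Peano's theorem, the equation

$$v'(t)=y_1\bigl(G(x^0+te_1,v(t))\bigr),\qquad v(0)=w^0,$$

has a solution on some interval [0,t_0]. Put γ(t) = G(x⁰+te_1,v(t)). We claim that, for small s > 0,

$$|\gamma(t+s)-\gamma(t)|\le Cs^{1/\alpha},\tag{12}$$

with C independent of t and s.

Put r = s^{1/α} and p = γ(t). Suppose |γ(t+s) − p| ≥ Λr with Λ ≥ 1. Let Z be the arc of γ from time t until the first time its distance from p equals Λr. Let S be the closed r-neighbourhood of Z. For small s we have S ⊂ Ω, and

$$|S|\ge C^{-1}\Lambda r^k .$$

Consider the function

$$e(q)=w(q)-w(p)-y(p)\cdot(x(q)-x(p)).$$

On Z we have |y − y(p)| ≤ CΛ^αs, by (7). The derivative of e∘γ is y_1(γ) − y_1(p), so |e| ≤ CΛ^αs² on Z. If q is within r of a point q′ ∈ Z, then (7) gives

$$|e(q)-e(q')|\le Cs^2+|y(q')-y(p)|\,|x(q)-x(q')|\le C\Lambda^\alpha s^2 .$$

Thus |e| ≤ CΛ^αs² and |x − x(p)| ≤ Cs on all of S. It follows that

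$$|F(S)|\le C\Lambda^\alpha s^{n+2}=C\Lambda^\alpha r^k .$$

Now (11) gives Λ ≤ CΛ^α, so Λ is bounded. This proves (12).

Since 1/α > 1, (12) forces γ to be constant. But x(γ(t)) = x⁰+te_1, a contradiction. ∎

### Proof of Theorem B

Let B be the closed unit ball of ℝ^k, and suppose that an α-Hölder map f: B → ℍ is injective on Sⁿ = ∂B. Extend f to ℝ^k by composing with the nearest-point retraction onto B.

By Tietze's theorem and smoothing, there is a smooth map G: ℍ → ℝ^k with |G(f(p)) − p| < ¼ on Sⁿ. Choose a smooth n-form ω_0 on ℝ^k that agrees on {|ξ| ≥ ½} with the radial pull-back of the normalized volume form of Sⁿ. Put ω = G\*ω_0. For small ε,

$$\int_{S^n}f_\varepsilon^*\omega=1.\tag{13}$$

We correct ω as in Rumin's complex [Ru]. Call a form horizontal if it involves only the dx_i and dy_i, with smooth coefficients on ℍ. Multiplication by dθ = Σdx_i∧dy_i is an isomorphism from horizontal (n−1)-forms to horizontal (n+1)-forms. So there are horizontal forms ζ and β, of degrees n−1 and n, with

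$$d(\omega+\theta\wedge\zeta)=\theta\wedge\beta .$$

Applying d and taking the horizontal part gives dθ∧β = 0.

The kernel of multiplication by dθ on Λⁿ(ℝ^{2n})\* is an irreducible representation of Sp(2n,ℝ) [FH, §17.2], and it contains dx_1∧…∧dx_n. Hence

$$\beta=\sum_j\varphi_j\,A_j^*(dx_1\wedge\dots\wedge dx_n)$$

for finitely many smooth functions φ_j and symplectic matrices A_j.

Let A_j act on ℍ by acting on (x,y) and fixing z. This is a linear automorphism that preserves θ and is Lipschitz for d_c. By Proposition 5 applied to A_j∘f, the forms

$$f_\varepsilon^*\bigl(\theta\wedge A_j^*(dx_1\wedge\dots\wedge dx_n)\bigr)$$

tend to zero weak-\*. The functions φ_j∘f_ε converge uniformly on B. Therefore ∫_B f_ε\*(θ∧β) → 0.

On Sⁿ, (8) gives

$$|f_\varepsilon^*(\theta\wedge\zeta)|\le C\varepsilon^{2\alpha-1+(n-1)(\alpha-1)}=C\varepsilon^{1/(n+2)}.$$

Stokes' theorem now shows that ∫_{Sⁿ} f_ε\*ω → 0. This contradicts (13). ∎

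### Proof of Corollary C

Theorem A gives (1) ⇒ (2). Restriction to a k-plane gives (2) ⇒ (3). Theorem B, applied to a small (n+1)-ball, gives (3) ⇒ (1).

Assume (2), with homeomorphism f. Let g be a continuous map from a compact metric space to ℍ. Approximate f^{-1}∘g uniformly by Lipschitz maps to ℝ^{2n+1}, and compose them with f. This gives (4).

Finally, let α ≥ α_n. Take a continuous map from the closed unit ball B ⊂ ℝ^{n+1} to ℍ whose front projection is the identity. The front projection of any sufficiently close map has degree 1 near 0. By Lemma 4(a) and Proposition 5, such a map cannot be α-Hölder. So (4) ⇒ (1). ∎
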